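\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Symp}{\mathrm{Symp}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\PGW}{\mathrm{PGW}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\p}{\partial}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{Parametric Gromov--Witten invariants and the order of Dehn twists in closed four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\it
Let $L$ be a Lagrangian sphere in a closed symplectic four-manifold $X$ that is neither rational nor ruled. We prove that the Dehn twist along $L$ has infinite order up to Hamiltonian isotopy, unless $[L]$ is the difference of two exceptional classes. This exception is necessary. If $b_1(X)=0$, or if $X$ is K\"ahler, the twist has infinite order in the symplectic mapping class group. The same method gives, for each $k\ge1$, closed simply connected symplectic manifolds $M$ of every even dimension at least ten for which $\pi_k\Ham(M)$ has infinite rank. The proofs combine relative parametric Gromov--Witten invariants with a vanishing theorem for Hamiltonian fibrations over spheres.
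\end{abstract}

\section{Introduction}

Let $(M,\omega)$ be a closed connected symplectic manifold, with symplectomorphism group $\Symp(M)$ and Hamiltonian group $\Ham(M)$. A Lagrangian sphere $L$ in a four-manifold determines a Dehn twist $\tau_L$, well defined up to Hamiltonian isotopy. We address two questions.
\begin{description}
\item[(1)] In a closed four-manifold, does $\tau_L$ have infinite order up to isotopy?
\item[(2)] For $M$ simply connected and $k\ge1$, is $\pi_k\Ham(M)$ finitely generated?
\end{description}
The smooth analogues are understood. The square $\tau_L^2$ is smoothly isotopic to the identity, and $\Diff(M)$ has finitely generated homotopy groups when $M$ is simply connected of even dimension at least six \cite{BKK}.

Seidel \cite{Se3} proved that $\tau_L^2$ is symplectically nontrivial in minimal, simply connected, non-rational four-manifolds with $b_2\ge3$. Infinite order has been proved for special closed manifolds, such as K3 surfaces \cite{Se2}, certain hypersurfaces \cite{To} and certain rational surfaces \cite{Se3,LLW}. For K3 surfaces, Seiberg--Witten theory also shows that squared twists are independent \cite{Sm,ME}. On other four-manifolds it detects loops of symplectic forms \cite{Lin,ME}, but does not decide whether they give nontrivial mapping classes. Concerning (2), the smoothly trivial symplectic mapping class group of a K3 surface can be infinitely generated \cite{SS,Sm}. We know of no published analogue for $k\ge1$ in dimension six or more.

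Both questions can be approached through Kronheimer's fibration \cite{K}
\begin{equation}\label{fib}
\Symp(M)\cap\Diff_0(M)\longrightarrow\Diff_0(M)\longrightarrow\mathcal S,
\end{equation}
where $\mathcal S$ is the space of forms isotopic to $\omega$. We use an idea of Bu\c se \cite{B}. Take a ball of almost complex structures whose boundary is tamed by forms giving zero area to a class $D$. The count of curves in class $D$ over the ball is then a relative invariant. If it is nonzero, one gets a dichotomy: either there is a nontrivial homotopy class of symplectomorphisms of $\omega$, or a new class appears for nearby forms. In the second case there is a Hamiltonian fibration over a sphere whose fibres contain a nonzero count of curves in class $D$. We show that in our situations no such fibration exists.

\medskip
\noindent{\bf Outline of the methods}

Section {\bf 2} concerns the parametric invariants $\PGW^Q_A$ of a Hamiltonian fibration $Q$ over a sphere. Call $x\in H^2(M;\R)$ \emph{inert} if, for some $J$ tamed by a form deformation equivalent to $\omega$, the class $x$ vanishes on every $J$-holomorphic sphere.

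\begin{theorem}\label{vanish}
Let $Q\to S^d$, $d\ge2$, be a Hamiltonian fibration with fibre $M$. Let $x$ be an inert class with $x^2=0$, and let $A\in H_2(M)$ satisfy $x(A)\neq0$. If the restriction $b$ of $\tilde b\in H^*(Q)$ to $M$ satisfies $x\cup b=0$, then $\PGW^Q_A(\tilde b)=0$.
\end{theorem}

The proof rests on the invertibility of the Seidel element \cite{Se1,LMP,M2} and on associativity in the total space. McDuff \cite{M2} used the same two tools to study the cohomology ring of a fibration over $S^2$.

In section {\bf 3} we implant Kronheimer's resolution families in closed manifolds and compute their relative invariants. Section {\bf 4} draws the consequences. Throughout, ``rational or ruled'' includes blow-ups, and an \emph{exceptional class} is the class of a symplectic sphere of square $-1$. Our main result is the following.

\begin{theorem}\label{main}
Let $(X,\omega)$ be a closed symplectic four-manifold that is neither rational nor ruled. Let $L\subset X$ be a Lagrangian sphere whose class is not the difference of two exceptional classes.

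{\bf i)} No nonzero power of $\tau_L$ is a Hamiltonian diffeomorphism.

{\bf ii)} If $[\omega]\cup\cdot:H^1(X;\R)\to H^3(X;\R)$ is injective, for instance if $b_1(X)=0$ or $X$ is K\"ahler, then $\tau_L$ has infinite order in $\pi_0\Symp(X)$.
\end{theorem}

The condition on $[L]$ is automatic when $X$ is minimal, and it cannot be dropped in general. Blow up two points of a Darboux ball with equal small weights. A collision of the points has a vanishing cycle $L$ in the class $E_1-E_2$, and $\tau_L^2$ is the monodromy along a loop in the space of ordered pairs of distinct points of the ball. That space is simply connected, so $\tau_L$ has order two; compare \cite{Se3}.

Different twists are independent, and they remain so after taking products.

\begin{theorem}\label{indep}
Let $X$ and $L_1,\dots,L_r$ be as in Theorem \ref{main}, with $[L_i]\ne\pm[L_j]$ for $i\ne j$. Let $Y$ be a closed symplectic manifold, possibly a point, and assume $b_1(X\times Y)=0$. Then the subgroup of $\pi_0\Symp(X\times Y)$ generated by the $\tau_{L_i}^2\times\id$ has abelianization $\Z^r$.
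\end{theorem}

Replacing $(-2)$-spheres by $(-p)$-spheres answers question (2).

\begin{theorem}\label{rank}
Let $k\ge1$. Let $n\ge2$ if $k$ is even, and $n\ge5$ if $k$ is odd. There is a closed simply connected symplectic $2n$-manifold $M$ such that the kernel of $\pi_k\Ham(M)\to\pi_k\Diff(M)$ has infinite rank. In particular $\pi_1\Ham(M)$ need not be finitely generated for simply connected $M$.
\end{theorem}

The results have two limits. Without the hypothesis of Theorem \ref{main}(ii), we do not exclude that a power of $\tau_L$ is isotopic to the identity by an isotopy with nonzero flux. Also, Theorem \ref{indep} concerns the subgroup generated by the twists. For K3 surfaces, \cite{ME} proves independence in the abelianization of the whole smoothly trivial group, which our method does not give.

\section{Parametric GW invariants over spheres}

Cohomology has real coefficients, and curve classes lie in $H_2(\,\cdot\,;\Z)/\text{torsion}$. We write $\langle a_1,\dots,a_m\rangle_A$ for the genus zero Gromov--Witten invariants of a closed symplectic manifold \cite{FO,LT,R}. We use deformation invariance, the divisor axiom and associativity. We also use that an invariant is the integral over the moduli space whenever all stable maps in the class are regular embedded spheres, and so vanishes if there are none.

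\subsection{Definition and properties}

Inert classes have two immediate properties. If $x$ is inert on $M$, its pullback to a product $M\times Y$ is inert, as one sees from a product almost complex structure. Also $\langle x,a,c\rangle_A=x(A)\langle a,c\rangle_A=0$ for $A\ne0$, so quantum multiplication by $x$ is the cup product:
\begin{equation}\label{classical}
x*c=x\cup c\qquad\text{for all }c.
\end{equation}

We need the following results of Lalonde and McDuff \cite{LM}.
\begin{description}
\item[(LM1)] A symplectic fibration over $S^d$, $d\ge2$, is Hamiltonian if and only if the class of the fibre form extends to the total space.
\item[(LM2)] For a Hamiltonian fibration over $S^d$, every cohomology class of the fibre extends to the total space.
\item[(LM3)] For any symplectic fibration over $S^2$ with fibre $M$, the Wang derivation $\p:H^*(M)\to H^{*-1}(M)$ satisfies $\p^2=0$.
\end{description}
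Recall that a class extends to the total space exactly when the Wang derivation kills it.

Let $Q\to S^d$ be a Hamiltonian fibration with fibre $M$. It is convenient to express its parametric invariants as ordinary invariants of a closed manifold. If $d$ is even, put $T=T^{d-2}$ and $\theta=1$. If $d$ is odd, put $T=T^{d-2}\times S^1$ and let $\theta\in H^1(T)$ be the generator coming from the last factor. Fix a closed ball $B_0\subset S^d$. Choose a smooth degree one map $S^2\times T^{d-2}\to S^d$ that is constant on $\{\infty\}\times T^{d-2}$ and is a diffeomorphism over $B_0$. Let $f:S^2\times T\to S^d$ be the induced map, and put $P=f^*Q$.

Take a closed extension to $Q$ of the fibre forms, pull it back to $P$, and add a large multiple of a product symplectic form on $S^2\times T$. The result is a symplectic form $\Omega$ on $P$. The projection $P\to S^2$ is a Hamiltonian fibration, whose fibre over $\infty$ is the symplectic product $M\times T$.

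\begin{definition}
For $0\ne A\in H_2(M)$ and $\tilde b\in H^*(Q)$, put
$$\PGW^Q_A(\tilde b)=\langle f^*\tilde b\cup\theta\rangle^P_A .$$
\end{definition}

Theorem \ref{vanish} holds for every choice of $f$.

Let $(J_t)$ be a smooth family of almost complex structures on $M$. A $J_t$-holomorphic sphere is \emph{parametric regular} if the variations of $t$ cover the cokernel of its linearized Cauchy--Riemann operator. Suppose that the $J_t$ are the restrictions to the fibres of an almost complex structure on the total space, for which the projection is holomorphic. Then a sphere in a fibre is parametric regular if and only if it is regular in the total space \cite[\S2.2]{B}. The reason is that the horizontal part of the linearization is the $\bar\p$-operator of a trivial bundle over $S^2$, which is onto and has the constants as its kernel.

\begin{lemma}\label{count}
Trivialize $Q$ smoothly over $B_0$, and let $(J_t)$ be tame almost complex structures on the fibres of $Q$. Suppose that every stable $J_t$-holomorphic map of genus zero in class $A$ is a parametric regular embedded sphere lying over the interior of $B_0$. Let $ev:\mathcal C\to M$ be the universal curve over their moduli space. Then, with $b=\tilde b|_M$,
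$$\PGW^Q_A(\tilde b)=\pm\int_{\mathcal C}ev^*b .$$
\end{lemma}

\begin{proof}
Choose a smooth connection on $Q$ that is the product connection over $B_0$. Give $P$ the almost complex structure equal to $J_t$ on vertical spaces and to the lift of the complex structure of $S^2\times T$ on horizontal spaces. It is tamed by $\Omega$ if the base is large enough. Stable maps in class $A$ project to points of $S^2\times T$. They are therefore the given spheres, and they are regular in $P$. Their universal curve is $\mathcal C$ if $d$ is even, and $\mathcal C\times S^1$ if $d$ is odd. In the second case $\theta$ integrates to one over the circle.
\end{proof}

\subsection{A vanishing criterion}

Let $P\to S^2$ be a Hamiltonian fibration with closed fibre $F$ and symplectic form $\Omega$ as above. Let $i:F\to P$ be the inclusion and $i_!$ its Gysin map, and put $\varepsilon=i_!1$. The \emph{degree} of a class $A\in H_2(P)$ is $\varepsilon(A)$.

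After a small perturbation of $\Omega$, we may assume that distinct curve classes have distinct areas. The fibres stay symplectic and the invariants do not change. We work with cohomology of even degree over the Novikov field
$$\Lambda=\Big\{\sum c_jz^{\lambda_j}: c_j\in\R,\ \lambda_j\to\infty\Big\},$$
so all products are commutative. Write $(\,,\,)$ for the Poincar\'e pairing and $*$ for the quantum product of $F$. On $P$, define $*_0$ and a symmetric trilinear form $\Phi$ by
$$(v*_0w,y)=\sum_{\deg A=0}\langle v,w,y\rangle_Az^{\Omega(A)},\qquad
\Phi(v,w,y)=\sum_{\deg A=1}\langle v,w,y\rangle_Az^{\Omega(A)} .$$

\begin{theorem}[\cite{LMP,M2}]\label{seidel}
For every Hamiltonian fibration $P\to S^2$ with closed fibre $F$, the following hold.

{\bf i)} The map $i^*$ is onto, and its kernel is the image of $i_!$.

{\bf ii)} Classes of negative degree have zero invariants, and $v*_0i_!a=i_!(i^*v*a)$.

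{\bf iii)} The Seidel element $S$, defined by $(S,c)=\Phi(\varepsilon,\varepsilon,i_!c)$, is invertible for $*$.
\end{theorem}

Part (ii), together with $i^*i_!=0$ and the symmetry of the invariants, gives
$$i_!a*_0i_!c=0,\qquad i^*(v*_0w)=i^*v*i^*w .$$
Consider the terms of degree one in the associativity equation of $P$. Since negative degrees do not contribute, they say that
\begin{equation}\label{wdvv}
\Psi(v,w;y,y')=\Phi(v*_0w,y,y')+\Phi(v,w,y*_0y')
\end{equation}
is symmetric in its four arguments.

\begin{proposition}\label{two}
Let $x\in H^2(F)$ be inert with $x^2=0$. Let $\tilde b\in H^*(P)$ satisfy $x\cup i^*\tilde b=0$. Then $\langle\tilde b\rangle^P_A=0$ for every $A\in H_2(F)$ with $x(A)\ne0$.
\end{proposition}

\begin{proof}
Odd classes have zero one-point invariants, so assume that $\tilde b$ is even. Let $\mathcal K$ be the kernel of $x\cup\cdot$ on $H^{\rm even}(F)$. By (\ref{classical}), $\mathcal K\otimes\Lambda$ is the kernel of $x*\cdot$.

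\emph{Step 1.} Given $a$, choose $v$ with $i^*v=a$. The identity
$\Psi(v,\varepsilon;\varepsilon,i_!c)=\Psi(v,i_!c;\varepsilon,\varepsilon)$ reads
\begin{equation}\label{module}
\Phi(i_!a,\varepsilon,i_!c)=\Phi(i_!(a*c),\varepsilon,\varepsilon)=(S,a*c).
\end{equation}
Take $a=x$ and $c\in\mathcal K$. The right side vanishes. By the divisor axiom the left side is $\sum_{\deg\sigma=1}\langle i_!x,i_!c\rangle_\sigma z^{\Omega(\sigma)}$. Distinct classes have distinct areas, so
\begin{equation}\label{each}
\langle i_!x,i_!c\rangle_\sigma=0\qquad\text{for all $c\in\mathcal K$ and all $\sigma$ of degree one.}
\end{equation}

\emph{Step 2.} Choose an extension $\tilde x\in H^2(P)$ of $x$. We have $i^*(\tilde x*_0\tilde x)=x*x=0$, so $\tilde x*_0\tilde x=i_!\rho$ for some $\rho\in H^{\rm even}(F)\otimes\Lambda$. Let $c\in\mathcal K$. By (\ref{module}),
$$\Psi(\tilde x,\tilde x;\varepsilon,i_!c)=\Phi(i_!\rho,\varepsilon,i_!c)=(S,\rho*c)=(\rho,S*c).$$
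On the other hand $\tilde x*_0i_!c=i_!(x*c)=0$. The divisor axiom and (\ref{each}) therefore give
$$\Psi(\tilde x,\varepsilon;\tilde x,i_!c)=\Phi(i_!x,\tilde x,i_!c)=\sum_{\deg\sigma=1}\tilde x(\sigma)\,\langle i_!x,i_!c\rangle_\sigma z^{\Omega(\sigma)}=0 .$$
By the symmetry of (\ref{wdvv}) and linearity, $(\rho,S*c)=0$ for all $c\in\mathcal K\otimes\Lambda$.

\emph{Step 3.} Multiplication by $S$ is invertible and commutes with $x*\cdot$. It therefore maps $\mathcal K\otimes\Lambda$ onto itself, and so $\rho$ is orthogonal to $\mathcal K$. In particular
$$0=(\rho,i^*\tilde b)=(\tilde x*_0\tilde x,\tilde b)=\sum_{\deg A=0}\langle\tilde x,\tilde x,\tilde b\rangle_Az^{\Omega(A)} .$$
Each coefficient vanishes. For $A\ne0$ the coefficient is $x(A)^2\langle\tilde b\rangle_A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vanish}]
Apply Proposition \ref{two} to $P=f^*Q\to S^2$, with fibre $F=M\times T$. The pullback of $x$ to $F$ is inert and has square zero. The class $f^*\tilde b\cup\theta$ restricts on $F$ to $b\times\theta$, which is killed by $x$.
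\end{proof}

\section{Resolution families and their relative invariants}

\subsection{The local model}

We recall the simultaneous resolution of the singularity $\C^2/\Z_p$, $p\ge2$, used in \cite{K,B}. A point of $\mathcal W=\mathcal O(-1)^{\oplus p}$ is a line in $\C^2$ together with $p$ vectors $(a_i,b_i)$ on that line. Let $\sigma:\mathcal W\to\C^{2p}$ forget the line. This map is proper, contracts the zero section $\Sigma$, and is an embedding elsewhere. The kernel of $d\sigma$ is $T\Sigma$. The map
$$t:\mathcal W\to\C^{p-1},\qquad t_i=a_i-b_{i+1},$$
is linear and onto on each fibre of the bundle, so it is a holomorphic submersion. Its zero fibre $\mathcal W_0$ is the total space of $\mathcal O(-p)$. The other fibres $\mathcal W_t$ are affine surfaces.

\begin{lemma}\label{model}
Let $W$ be the disc bundle of degree $-p$ over $\Sigma$. There are a closed ball $U\subset\C^{p-1}$ centred at $0$, complex structures $I_t$ on $W$ for $t\in U$, and a one-form $\lambda$ on $W\times U$ with restrictions $\lambda_t$, having the following properties.

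{\bf a)} Near $\p W\times U$, the form $\lambda$ is pulled back from $W$.

{\bf b)} The quantity $N_t(v)=d\lambda_t(v,I_tv)$ is nonnegative. For $v\ne0$ it vanishes exactly when $t=0$ and $v\in T\Sigma$. Moreover $|d\lambda(v,h)|\le C\,N_t(v)^{1/2}|h|$ for $v$ tangent to $W$ and $h$ tangent to $U$.

{\bf c)} The sphere $\Sigma$ is $I_0$-holomorphic and parametric regular, and $T_0U$ maps isomorphically onto the cokernel of its linearized operator.

{\bf d)} For $t\ne0$, $(W,\lambda_t)$ is a Liouville domain whose completion is Weinstein of finite type. If $p=2$, the completion is $T^*S^2$, and the monodromy of the forms $d\lambda_t$ around $\p U$ is the squared Dehn twist, up to compactly supported symplectic isotopy.
\end{lemma}

\begin{proof}
Start from the pullback by $\sigma$ of the standard Liouville form of $\C^{2p}$. For small $t$ the hypersurfaces $\mathcal W_t\cap\{|\sigma|=1\}$ form a smooth family of contact manifolds. Gray's theorem and the Liouville flows give a smooth family of embeddings into $\mathcal W_t$ of one fixed piece of the symplectization, preserving the Liouville forms. These collars bound compact domains. Extend the identification of the collars to a smooth trivialization $W\times U$ of the family of domains. On the collar, our one-form differs from a pullback only by terms that vanish on the fibres. Cutting these terms off near $\p W$ gives $\lambda$ and proves (a).

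With the standard normalization, $N_t(v)=|d\sigma(v)|^2$. This gives the first two claims of (b). The inequality is the Cauchy--Schwarz inequality near $\Sigma\times\{0\}$, and follows from compactness elsewhere.

The normal bundle of $\Sigma$ in $\mathcal W$ is $\mathcal O(-1)^{\oplus p}$, so $\Sigma$ is regular in $\mathcal W$ and hence parametric regular. The cokernel $H^1(\mathcal O(-p))$ has complex dimension $p-1$. This proves (c).

The function $|\sigma|^2$ is strictly plurisubharmonic on $\mathcal W_t$ for $t\ne0$, which gives the first claim of (d); see \cite{CE}. For $p=2$, suitable unitary coordinates write $\mathcal W_t$ as $z_1^2+z_2^2+z_3^2=t^2/2$. So the family is the double cover of the standard Lefschetz fibration, whose monodromy is the Dehn twist \cite[\S1]{Se3}.
\end{proof}

Fix $t_0\in\p U$. A \emph{copy of $W$} in a symplectic four-manifold $(X,\omega)$ is a symplectic embedding of $(W,\kappa\,d\lambda_{t_0})$ for some $\kappa>0$. We absorb $\kappa$ into $\lambda$. Its \emph{class} is $D=[\Sigma]\in H_2(X)$, and it satisfies
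$$\omega(D)=0,\qquad D^2=-p,\qquad c_1(D)=2-p .$$
By (d) and the Liouville flow, every neighbourhood of a Lagrangian sphere $L$ contains a copy of $W$ with $p=2$. Composing with the cotangent lift of the antipodal map, we can make its class either of $\pm[L]$.

\subsection{Wall families}

\begin{definition}
Let $B$ be a closed oriented ball of dimension $d\ge2$, with a base point on $\p B$. A \emph{wall family} on $(M,\omega)$ in class $D$ is a smooth family $\mathcal F=(J_t,\omega_t)_{t\in B}$ of almost complex structures and closed two-forms such that:
\begin{itemize}
\item $[\omega_t]=[\omega]$ for all $t$, and $\omega_t=\omega$ at the base point;
\item $\omega_t(v,J_tv)\ge0$ for all $t$ and $v$;
\item there is a closed submanifold $\mathcal C\subset M\times\operatorname{int}B$, fibred by parametric regular $J_t$-holomorphic spheres in class $D$, such that equality holds exactly for the vectors tangent to these spheres.
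\end{itemize}
Its \emph{relative invariant} is $\PGW(\mathcal F;b)=\int_{\mathcal C}b$ for $b\in H^*(M)$, where $\mathcal C$ has the orientation of the moduli space.
\end{definition}

The class $D$ has zero area. Hence every stable $J_t$-holomorphic map of zero area covers one of the spheres of $\mathcal C$. Thus $\PGW(\mathcal F;\cdot)$ is the relative parametric invariant of \cite{B}. It changes sign with the orientation of $B$.

For $t\in\p B$ the form $\omega_t$ tames $J_t$. These forms define an element of $\pi_{d-1}\mathcal S$. Its image under the connecting map of (\ref{fib}) is denoted
$$\beta(\mathcal F)\in\pi_{d-2}\Symp(M).$$
By construction this class dies in $\pi_{d-2}\Diff(M)$.

The next construction produces wall families of both parities. For odd $j$ it twists by a cohomology class of a second factor, an idea that comes from McDuff \cite{M1} and Smith--Ward \cite{SW}.

\begin{proposition}\label{walls}
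Let $X$ contain a copy of $W$ in class $D$, and let $(Y,\omega_Y)$ be closed. Let $j=0$, or let $j$ be odd with $H^j(Y)\neq0$. Assume $d=2p-2-j\ge2$. For large $K$, and for every $K>0$ if $j=0$, the manifold $(X\times Y,\omega\oplus K\omega_Y)$ carries a $d$-dimensional wall family $\mathcal F$ in class $D$. There is a class $y'\in H^*(Y)$ such that
$$\PGW(\mathcal F;b\times y')=b(D)\qquad\text{for all }b\in H^2(X).$$
If $p=2$, $j=0$ and the copy of $W$ comes from a Lagrangian sphere $L$, then $\beta(\mathcal F)=\tau_L^{\pm2}\times\id$.
\end{proposition}

\begin{proof}
By Lemma \ref{model}(a), $\hat\omega=\omega+d(\lambda-\lambda_{t_0})$ is a closed form on $X\times U$. Extend $I_t$ over $X\setminus W$, smoothly in $t$, by $\omega$-tame structures. Fix a compatible $J_Y$ on $Y$.

We define a map $g:Y\times B\to U$. If $j=0$, take $B=U$ and $g(y,t)=t$. If $j$ is odd, a theorem of Serre gives a map $Y\to S^j$ that pulls the generator back to a class $y_0\ne0$. Let $g$ on $Y\times\p B$ be the composite
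$$Y\times S^{d-1}\to S^j\times S^{d-1}\to S^j\wedge S^{d-1}=\p U .$$
It has the constant value $t_0$ over the base point of $\p B$. Make it smooth, and extend it over $Y\times B$ so that $0$ is a regular value. In both cases the image in $Y$ of the closed manifold $g^{-1}(0)$ is Poincar\'e dual to $\pm y_0$, where $y_0=1$ if $j=0$.

Write $g_t=g(\cdot,t)$ and put
$$J_t=I_{g_t(y)}\oplus J_Y,\qquad \omega_t=(\id\times g_t)^*\hat\omega+K\omega_Y .$$
The forms $\omega_t$ are cohomologous to $\omega\oplus K\omega_Y$, and equal to it at the base point. Let $\xi=(v,h)\in TX\oplus TY$, and write $N=\hat\omega(v,I_{g_t(y)}v)$. Lemma \ref{model}(b) gives, for large $K$,
$$\omega_t(\xi,J_t\xi)\ \ge\ N-C'N^{1/2}|h|+(K-C')|h|^2\ \ge\ \tfrac12N+|h|^2 .$$
If $j=0$ the left side equals $N+K|h|^2$. So it vanishes exactly on the vectors tangent to the spheres $\Sigma\times\{y\}$ with $g(y,t)=0$. Thus $\mathcal C=\Sigma\times g^{-1}(0)$.

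The $Y$-component of the linearized operator of such a sphere is the standard $\bar\p$-operator, with kernel $T_yY$. The cokernel of the $X$-component is $T_0U$ by Lemma \ref{model}(c), and it is covered by $dg(T_yY\oplus T_tB)$. So the spheres are parametric regular. The operator on $\Sigma$ is the same at every point of $g^{-1}(0)$. Hence the moduli orientation is the preimage orientation, up to one overall sign, and
$$\PGW(\mathcal F;b\times y')=\pm\, b(D)\int_Yy_0\cup y' .$$
Poincar\'e duality provides $y'$. The last claim is Lemma \ref{model}(d).
\end{proof}

\section{Consequences for symplectomorphism groups}

\subsection{From relations to Hamiltonian fibrations}

Let $\mathcal F_1,\dots,\mathcal F_r$ be wall families on $(M,\omega)$ of the same dimension $d$, in classes $D_1,\dots,D_r$. Suppose that a word in the $\beta(\mathcal F_i)$ is trivial in $\pi_{d-2}\Symp(M)$. Let $m_i$ be the sum of the exponents of $\beta(\mathcal F_i)$ in this word.

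We build a bundle $Q\to S^d$ from the relation. Inside a ball $B_0$, place disjoint copies of the $\mathcal F_i$, one for each letter, oriented according to its exponent. Extend the forms over the rest of $B_0$ by forms in $\mathcal S$, so that the family on $\p B_0$ represents the corresponding word in $\pi_{d-1}\mathcal S$. By (\ref{fib}) this family lifts to a map $\phi:\p B_0\to\Diff_0(M)$ with $\phi_t^*\omega_t=\omega$. Use $\phi$ to glue on a second ball carrying the constant form $\omega$. Spaces of tame structures are contractible, so the $J_t$ extend as well. The result is a smooth bundle $Q$ with fibrewise data $(J_t,\omega_t)$, and $\omega_t$ tames $J_t$ outside the copies of the wall families.

\begin{lemma}\label{perturb}
Let $u\in H^2(M)$ satisfy $u(D_i)>0$ for all $i$. For small $s>0$, the bundle $Q$ carries fibrewise symplectic forms in the class $[\omega]+su$ that tame the $J_t$.
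\end{lemma}

\begin{proof}
A partition of unity on $S^d$ gives fibrewise closed forms $\eta_t$ in the class $u$. They have positive integral over each sphere of each $\mathcal C$. So their restriction to such a sphere differs from a positive area form by $d\mu$, where $\mu$ can be chosen to vary smoothly with the sphere. Extend $\mu$ to a one-form on $Q$ and subtract its fibrewise differential from $\eta_t$. Now $\eta_t$ is positive on all these spheres.

On the compact set of vertical unit vectors, the function $\omega_t(v,J_tv)$ is nonnegative, and $\eta_t(v,J_tv)$ is positive on its zero set. Hence $\omega_t+s\eta_t$ tames $J_t$ for all small $s>0$.
\end{proof}

\begin{proposition}\label{key}
Assume that no $D_i$ is a positive multiple of another, and that some $u\in H^2(M)$ is positive on all of them. If $d=2$, assume also that $[\omega]$ and $u$ extend to $Q$. Fix $i$, and suppose that there are an inert class $x$ and a class $b$ with
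$$x^2=0,\qquad x(D_i)\ne0,\qquad x\cup b=0,\qquad\PGW(\mathcal F_i;b)\ne0 .$$
Then $m_i=0$.
\end{proposition}

\begin{proof}
Give $Q$ the forms of Lemma \ref{perturb}. Their class $a=[\omega]+su$ extends to $Q$. For $d=2$ this is assumed, and for $d\ge4$ it follows from the Wang sequence. For $d=3$ the Wang derivation sends $a$ to a constant $\p a$. With $\dim M=2n$ we have $0=\p(a^{n+1})=(n+1)(\p a)\,a^n$, so $\p a=0$. By (LM1), $Q$ is Hamiltonian. By (LM2), $b$ has an extension $\tilde b$. The class $x$ is still inert, since the fibre form is deformation equivalent to $\omega$.

A stable $J_t$-holomorphic map in class $D_i$ has zero $\omega_t$-area. So it covers a sphere belonging to a copy of some $\mathcal F_l$, and $D_i$ is a positive multiple of $D_l$. Then $l=i$ and the cover has degree one. Lemma \ref{count} gives
$$\PGW^Q_{D_i}(\tilde b)=\pm\, m_i\,\PGW(\mathcal F_i;b).$$
The left side is zero by Theorem \ref{vanish}.
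\end{proof}

We next find the classes $x$ and $b$ in dimension four. Let $X$ be neither rational nor ruled. We use two standard facts \cite{M3,MS}. First, $X$ has finitely many exceptional classes $E_1,\dots,E_l$, and they are pairwise orthogonal. Second, a connected embedded symplectic surface in $X$ with $c_1\ge1$ is an exceptional sphere. Identify $H^2(X)$ with $H_2(X;\R)$, and let $V$ be the orthogonal complement of the $E_i$.

\begin{lemma}\label{xb}
Suppose that $V$ is indefinite. Let $D$ be a class with $D^2\ne0$ that is not orthogonal to $V$. Then there are $x,b\in H^2(X)$, with $x$ inert, such that
$$x^2=0,\qquad x(D)\ne0,\qquad x\cup b=0,\qquad b(D)\ne0 .$$
\end{lemma}

\begin{proof}
For generic tame $J$, every simple $J$-holomorphic sphere has $c_1\ge1$. Perturb it to a positively immersed symplectic sphere and smooth the double points. The resulting surface lies in the same class, and by the second fact this class is exceptional. Hence every element of $V$ is inert.

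The isotropic vectors of the indefinite space $V$ span it, so one of them, $x$, has $x(D)\ne0$. Since $D^2\ne0$, the class $D$ is not a multiple of $x$. So some $b$ is orthogonal to $x$ but not to $D$.
\end{proof}

\subsection{Dehn twists}

Let $L$ be as in Theorem \ref{main}, and put $\delta=[L]$. The twist acts on homology by $A\mapsto A+(A\cdot\delta)\delta$, and it permutes the $E_i$. Suppose that $e=E_i\cdot\delta\ne0$. Then $e\delta=E_j-E_i$ for some $j\ne i$. Taking squares gives $e=\pm1$, which the hypothesis on $L$ excludes. So $\delta\in V$. The space $V$ also contains a class of positive square, so it is indefinite. Thus Lemma \ref{xb} applies to $\pm\delta$.

\begin{proof}[Proof of Theorem \ref{indep}]
Choose $u\in H^2(X)$ that is nonzero on every $[L_i]$, and orient the spheres so that $u([L_i])>0$. Proposition \ref{walls}, with $p=2$ and $j=0$, gives wall families on $X\times Y$ in the classes $[L_i]$, with $\beta(\mathcal F_i)=\tau_{L_i}^{\pm2}\times\id$. These classes are distinct and all have square $-2$ in $X$, so none is a positive multiple of another.

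Since $H^1(X\times Y)=0$, every degree two class extends to any bundle over $S^2$ with this fibre. Apply Proposition \ref{key} with the classes $x$ and $b\times y'$ given by Lemma \ref{xb} and Proposition \ref{walls}. It shows that in every relation among the $\tau_{L_i}^2\times\id$, each generator has exponent sum zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $\tau_L^{2m}$ is symplectically isotopic to the identity for some $m>0$. In case (i), take the isotopy to be Hamiltonian. Let $\mathcal F$ be the wall family on $X$ in class $\delta$. Form $Q\to S^2$ from the relation $\beta(\mathcal F)^m=1$, and let $\p$ be its Wang derivation. By Lemma \ref{xb} and Proposition \ref{key}, we reach a contradiction once we show that $\p[\omega]=0$ and that $\p u=0$ for some $u$ with $u(\delta)>0$.

\emph{The class $[\omega]$ in case (i).} The forms $\omega_t$ differ from $\omega$ by differentials of one-forms supported in $W$. So Moser's isotopy is supported in $W$. Its endpoint is isotopic to $\tau_L^{\pm2m}$ inside a Weinstein neighbourhood of $L$. That isotopy is Hamiltonian, because $H^1_c(T^*S^2)=0$. We may therefore take the clutching loop $\phi$ to be Moser's isotopy followed by a Hamiltonian isotopy.

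Up to sign, the value of $\p[\omega]$ on a loop $\gamma\subset X$ is the area of the torus that $\gamma$ sweeps out under $\phi$. Move $\gamma$ off $W$. The first part of $\phi$ fixes $\gamma$, and the second part has zero flux. Hence $\p[\omega]=0$.

\emph{The class $[\omega]$ in case (ii).} Every class in $H^1(X)$ vanishes on $L$, so its cup product with $\delta$ is zero. Thus $\p(\delta^2)=2\,\delta\cup\p\delta=0$. As $\delta^2\ne0$, the map $\p$ vanishes on $H^4(X)$. Then $2[\omega]\cup\p[\omega]=\p([\omega]^2)=0$, and the hypothesis gives $\p[\omega]=0$.

\emph{The class $u$.} By Lemma \ref{perturb}, applied to any class that is positive on $\delta$, the bundle $Q$ is a symplectic fibration. So $\p^2=0$ by (LM3). For $v\in H^2(X)$ and $a\in H^3(X)$ we have $0=\p(v\cup a)=\p v\cup a+v\cup\p a$. Therefore the orthogonal complement of $\ker\p$ in $H^2(X)$ is $\p H^3(X)$.

If $\delta$ were orthogonal to $\ker\p$, it would lie in $\p H^3(X)\subset\ker\p$. This would give $\delta^2=0$, which is false. So some $u\in\ker\p$ has $u(\delta)\ne0$, and after a change of sign $u(\delta)>0$.
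\end{proof}

\subsection{Higher homotopy groups}

\begin{lemma}\label{orbit}
For each $p\ge3$ there is a closed simply connected symplectic four-manifold $X$ containing a copy of $W$ whose class $D$ has an infinite orbit under $\Symp(X)$.
\end{lemma}

\begin{proof}
By Lemma \ref{model}(d), $W$ embeds symplectically, as a deformation retract, in a Weinstein domain $W'$. The cocores of the two-handles generate $H_2(W',\p W')$. So one of them is a Lagrangian disc $\Delta$ with $\Delta\cdot D\ne0$. Attach a Weinstein handle along $\p\Delta$. Its core closes $\Delta$ up to a Lagrangian sphere $L_0$ with $L_0\cdot D\ne0$.

Next attach Weinstein handles along the boundaries of four parallel cocores of this new handle. This plumbs onto $L_0$ four disjoint Lagrangian spheres $L_1,\dots,L_4$ that miss $W'$. Orient them so that $L_0\cdot L_i=1$.

The resulting Weinstein domain is simply connected. Etnyre, Min and Mukherjee \cite{EMM} proved that every weakly fillable contact three-manifold has a simply connected concave filling. Gluing one on gives a closed simply connected manifold $X$.

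The class $\nu=2L_0+L_1+\dots+L_4$ is orthogonal to $L_0,\dots,L_4$, and $\nu\cdot D=2L_0\cdot D\ne0$. Let $G$ be the group generated by the five twists; it fixes $\nu$. Suppose that the $G$-orbit of $D$ has finitely many elements, say $q$, and let $\bar D$ be their sum. Then $\bar D$ is fixed by each twist, so it is orthogonal to each $L_i$ and hence to $\nu$. But $\nu\cdot\bar D=q\,\nu\cdot D\ne0$. So the orbit is infinite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rank}]
If $k$ is even, put $j=0$ and $Y=\CP^{n-2}$. If $k$ is odd, put $j=3$ and let $Y$ be the product of a smooth cubic threefold with $\CP^{n-5}$; then $H^3(Y)\ne0$. Put $d=k+2$ and $p=(k+4+j)/2$, so that $p\ge3$ and $d=2p-2-j$.

Let $X$ and $D$ be given by Lemma \ref{orbit}. Let $M=X\times Y$, with the form and the wall family $\mathcal F$ of Proposition \ref{walls}. Since $M$ is simply connected, $\Ham(M)$ is the identity component of $\Symp(M)$.

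If $b^+(X)$ were one, the isometries of $H^2(X;\Z)$ fixing $[\omega]$ would form a finite group, and the orbit of $D$ would be finite. So $b^+(X)>1$, and $X$ is neither rational nor ruled. The group $\Symp(X)$ permutes the exceptional classes, so it acts on $V^\perp$ through a finite group. The projection of $D$ to $V$ therefore has an infinite orbit. In particular it is nonzero. This orbit consists of lattice vectors of one fixed square, so $V$ is indefinite. Thus Lemma \ref{xb} applies to every class in the orbit of $D$.

Choose $\psi_1,\psi_2,\ldots\in\Symp(X)$ such that the classes $D_i=\psi_{i*}D$ are distinct. Let $\mathcal F_i$ be the image of $\mathcal F$ under $\psi_i\times\id$. Then $\PGW(\mathcal F_i;b\times y')=b(D_i)$ for all $b\in H^2(X)$. All the $D_i$ have square $-p$ in $X$, so none is a positive multiple of another. The class $u=-c_1(X)$ takes the value $p-2>0$ on each of them.

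Since $d\ge3$, Proposition \ref{key} applies to any relation $\sum m_i\,\beta(\mathcal F_i)=0$ and gives $m_i=0$ for all $i$. So the classes $\beta(\mathcal F_i)\in\pi_k\Ham(M)$ are linearly independent. They all vanish in $\pi_k\Diff(M)$.
\end{proof}

\end{document}
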